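# Unique continuation for many-body Schrödinger operators with critical potentials, and the Hohenberg–Kohn theorem in $L^{3/2}+L^\infty$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a nonzero solution of the $N$-body Schrödinger or Pauli equation, with particles in $\mathbb R^d$, $d\ge3$, cannot vanish on a set of positive measure if the external and interaction potentials and the Zeeman term lie in $L^{d/2}_{\rm loc}$ and the magnetic potential lies in $L^d_{\rm loc}$. Strong unique continuation holds if the magnetic potential is absent or lies in $L^q_{\rm loc}$ with $q>d$. We also treat $d=1,2$ and interactions among any number of bodies. The Hohenberg–Kohn theorem follows for Lieb's full class $L^{3/2}(\mathbb R^3)+L^\infty(\mathbb R^3)$. Previous $L^p$ results in three dimensions required $p>2$.

## 1. Introduction

Consider $N$ particles in $\mathbb R^d$ with Hamiltonian
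$$H(v)=\sum_{j=1}^N\Big((-i\nabla_j+A(x_j))^2+\sigma_j\cdot B(x_j)+v(x_j)\Big)+\sum_{i<j}w(x_i-x_j).$$
The potentials are real, $w$ is even, and the $\sigma_j$ are the spin matrices. No relation between $A$ and $B$ is assumed. Call $p$ *admissible for $d$* if
$$p=d/2\quad(d\ge3),\qquad 1<p<\infty\quad(d=2),\qquad p=1\quad(d=1).$$
These are the standard exponents for which $H(v)$ is defined as a form on $H^1$.

The Hohenberg–Kohn theorem [HK], the basis of density functional theory, says that a ground-state density determines $v$ up to a constant. Lieb [L] formulated the theory for $v\in L^{3/2}(\mathbb R^3)+L^\infty(\mathbb R^3)$. He pointed out that the proof needs ground states not to vanish on sets of positive measure; see also [LLS].

### Previous results

For one particle, sharp unique continuation theorems are due to Jerison–Kenig [JK], Wolff [W1], Koch–Tataru [KT1] and Regbaoui [R]. Applied in $\mathbb R^{dN}$, they require $v,w\in L^{dN/2}_{\rm loc}$.

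Georgescu [Ge] and Schechter–Simon [SS] obtained $N$-independent conditions for continuation from open sets. Laestadius–Benedicks–Penz [LBP] treated sets of positive measure under additional virial-type hypotheses. The best general result is due to Garrigue [G1, G2], who assumes
$$v,\ w,\ B,\ \operatorname{div}A\in L^p_{\rm loc},\quad p>\max(2d/3,2),\qquad A\in L^q_{\rm loc},\quad q>2d.$$
Csirik [C] recently reached $p>2$, $q=6$ for Coulomb-interacting electrons in $\mathbb R^3$, also allowing a quantized field. Corso has obtained Hohenberg–Kohn theorems for rougher potentials in non-interacting and one-dimensional systems; see the account in [C].

Following Simon [S, §C.9], Garrigue [G2] conjectured that his results hold for admissible $p$ and $q=2p$.

### New results

Let $X_1,\dots,X_J$ be arbitrary nonzero subspaces of $\mathbb R^n$. Let $d_\alpha=\dim X_\alpha$, let $\pi_\alpha$ be the orthogonal projection onto $X_\alpha$, and let $p_\alpha$ be admissible for $d_\alpha$.

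**Theorem 1.** *Let $0\le V_\alpha\in L^{p_\alpha}_{\rm loc}(X_\alpha)$ and $0\le W_\alpha\in L^{2p_\alpha}_{\rm loc}(X_\alpha)$. Let $D\subset\mathbb R^n$ be open and connected. Suppose that $u\in H^1_{\rm loc}(D;\mathbb C^L)$, $u\not\equiv0$, $\Delta u\in L^1_{\rm loc}$, and*
$$|\Delta u|\le\sum_{\alpha=1}^J\big(V_\alpha(\pi_\alpha x)|u|+W_\alpha(\pi_\alpha x)|\nabla u|\big).\tag{1}$$
*Then the following hold.*

*(a) $u\ne0$ almost everywhere.*

*(b) Let $x_0\in D$. Suppose that, for some $\varepsilon>0$, $\|W_\alpha\|_{L^{d_\alpha}(\pi_\alpha B_r(x_0))}=O(r^\varepsilon)$ whenever $d_\alpha\ge3$. Then $u$ does not vanish to infinite order at $x_0$.*

*(c) For every $x_0\in D$ and $\delta>0$, $\|u\|_{L^2(B_r(x_0))}\ge\exp(-r^{-\delta})$ for all sufficiently small $r$.*

Vanishing to infinite order means $\|u\|_{L^2(B_r(x_0))}=O(r^m)$ for every $m$. The hypothesis in (b) always holds at almost every point. It holds at every point if each relevant $W_\alpha$ lies in some $L^q_{\rm loc}$ with $q>d_\alpha$.

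**Corollary 2.** *Let $p$ be admissible for $d$, let $v,w,B\in L^p_{\rm loc}(\mathbb R^d)$, and let $A\in L^{2p}_{\rm loc}(\mathbb R^d)$. Every nonzero weak solution $\Psi\in H^1_{\rm loc}(\mathbb R^{dN})$ of $H(v)\Psi=E\Psi$ is nonzero almost everywhere. If $d\le2$, or if $A\in L^q_{\rm loc}$ for some $q>d$, then $\Psi$ has no zero of infinite order.*

**Corollary 3 (Hohenberg–Kohn).** *Let $p$ be admissible for $d$, let $v_1,v_2,w,B\in L^p+L^\infty$, and let $A\in L^{2p}+L^\infty$. Consider fermions or bosons. If $H(v_1)$ and $H(v_2)$ have normalized ground states with the same one-particle density, then $v_1-v_2$ is constant.*

This proves the conjecture in full for continuation from sets of positive measure, with no assumption on $\operatorname{div}A$. It also proves the strong form when there is no magnetic potential. For $d_\alpha\ge3$ the exponents $d_\alpha/2$ and $d_\alpha$ in Theorem 1 cannot be lowered, even for one particle [KT2].

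One case is not settled: strong continuation at *every* point when $d\ge3$ and $A$ is only in $L^d_{\rm loc}$. For the inequality (1), the corresponding statement is false when $d\ge5$ [W2]. We do not address general Kato-class or form-bounded potentials.

### Method and credits

The starting point is Zhang's treatment of NLS on product manifolds [Z]. He replaces the spectral projector of the whole Laplacian by the *joint* projectors of the factors. Each factor is estimated in its own mixed norm, and the estimates are assembled by commutativity and Minkowski's inequality. The exponents then depend on the factors rather than on the total dimension.

The sphere underlying the Jerison–Kenig estimate is not a product. We therefore pass to the harmonic oscillator, which is a product with respect to *every* orthogonal splitting of $\mathbb R^n$, and apply Zhang's principle there.

Other borrowed ideas are the following.

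- The link between Carleman estimates and the oscillator comes from the parabolic theory of Escauriaza and Vega [E, EV]. Jeong–Lee–Ryu [JLR] used Strichartz estimates in that setting.
- The treatment of pairs of subspaces builds on Iorio–O'Carroll [IO] and Keel–Tao [KeT].
- Adapting a linear weight to the solution is Wolff's idea [W1]. We need one weight that works for all subspaces, so we replace his covering lemma by an averaged inequality, Lemma 9.
- The passage from positive measure to infinite order is due to de Figueiredo–Gossez [FG].

## 2. Notation and standard tools

In iterated norms the leftmost norm is outermost, and a final unlabelled $L^2$ refers to all remaining variables. The space $\{0\}$ carries a unit point mass. Minkowski's inequality reads
$$\|f\|_{L^a_xL^b_y}\le\|f\|_{L^b_yL^a_x}\qquad(a\ge b).$$

Write $[a]=\frac12-\frac1a$. For $1\le\alpha\le J$ define $a_\alpha\in(2,\infty]$ by $[a_\alpha]=1/(2p_\alpha)$, and put
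$$E_\alpha=L^{a_\alpha}_{X_\alpha}L^2,\qquad E'_\alpha=L^{a'_\alpha}_{X_\alpha}L^2,\qquad \gamma_\alpha=\frac{d_\alpha}{4p_\alpha}\in(0,\tfrac12].$$
Thus $\gamma_\alpha=\frac12$ exactly when $d_\alpha\ge3$. Also put $E_0=E_0'=L^2$ and $\gamma_0=0$. Sums over $\alpha,\beta$ include $0$ unless they involve potentials. Constants may depend on $n$, $L$, the subspaces and the exponents.

Dropping the index, Hölder's inequality gives
$$\|Vf\|_{E'}\le\|V\|_p\|f\|_E,\qquad \|Wf\|_{E'}\le\|W\|_{2p}\|f\|_2,\qquad \|Wf\|_2\le\|W\|_{2p}\|f\|_E.\tag{2}$$
The Gagliardo–Nirenberg–Sobolev inequality on $X$, applied to $x\mapsto\|f(x,\cdot)\|_{L^2(X^\perp)}$, gives the first inequality below. The second follows by duality:
$$\|f\|_E\le C\|f\|_2^{1-2\gamma}\|\nabla f\|_2^{2\gamma},\qquad \|(\tau^2-\Delta)^{-1/2}F\|_2\le C\tau^{2\gamma-1}\|F\|_{E'}\quad(\tau>0).\tag{3}$$

Let $\mathcal N=\frac12(-\Delta+|y|^2-n)$, with spectrum $\{0,1,2,\dots\}$, and let $U(t)=e^{-it\mathcal N}$. Denote the corresponding operators on a subspace $X$ by $\mathcal N_X$ and $U_X$. Then $U=U_X\otimes U_{X^\perp}$.

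By Mehler's formula, $U_X(t)$ equals
$$f\mapsto|\sin t|^{-\dim X/2}\,\widehat f(\,\cdot/\sin t)$$
up to multiplication on both sides by unimodular functions. The Keel–Tao theorem [KeT], applied on intervals of length $\pi/2$, therefore gives
$$\|U_X(t)f\|_{L^\rho([0,2\pi];L^a(X))}\le C\|f\|_2,\qquad \frac1\rho=\frac{\dim X}2[a]\le\frac12,\tag{4}$$
for $a\ge2$, except when $\dim X=2$ and $a=\infty$.

We use the Riesz–Thorin theorem for mixed norms [BP], Stein's interpolation theorem for analytic families, and the following result.

**Multiplier theorem** (Weis [We]). *Let $\mathcal X,\mathcal Y$ be UMD spaces, with $\mathcal X$ of cotype 2 and $\mathcal Y$ of type 2. If $m\in C^1(\mathbb R;\mathcal B(\mathcal X,\mathcal Y))$ and $\|m(\sigma)\|+\|\sigma m'(\sigma)\|\le K$, then the Fourier multiplier $m$ maps $L^2(\mathbb R;\mathcal X)$ to $L^2(\mathbb R;\mathcal Y)$ with norm at most $CK$.*

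Weis assumes R-boundedness, which follows from uniform boundedness under these type and cotype hypotheses. The theorem applies to $\mathcal X=E'_\beta$ and $\mathcal Y=E_\alpha$ when $a_\alpha,a_\beta<\infty$.

## 3. The harmonic oscillator in mixed norms

**Lemma 4.** *Let $I$ be a finite set of consecutive integers, and let $\Pi_I=1_I(\mathcal N)$. Then $\|\Pi_If\|_{E_\alpha}\le C|I|^{\gamma_\alpha}\|f\|_2$.*

*Proof.* The case $\alpha=0$ is trivial. Otherwise drop the index. On the factor $X$,
$$1_I(\mathcal N_X)=\frac1{2\pi}\int_0^{2\pi}\sum_{\ell\in I}e^{it\ell}\,U_X(t)\,dt.$$
For $1/\rho=\gamma$, the Dirichlet kernel has $L^{\rho'}$ norm $O(|I|^\gamma)$. By (4), this operator maps $L^2(X)$ to $L^a(X)$ with norm $O(|I|^\gamma)$.

Expand $f=\sum_\mu f_\mu\otimes h_\mu$ in the Hermite basis of $L^2(X^\perp)$. Then
$$\Pi_If=\sum_\mu 1_{I-|\mu|}(\mathcal N_X)f_\mu\otimes h_\mu.$$
Orthogonality and Minkowski's inequality give
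$$\|\Pi_If\|_E^2\le\sum_\mu\|1_{I-|\mu|}(\mathcal N_X)f_\mu\|_a^2\le C|I|^{2\gamma}\|f\|_2^2.\qquad\square$$

At the critical exponents we also need an estimate that couples two different subspaces.

**Proposition 5.** *Let $X,Y\subset\mathbb R^n$ have dimensions $d_X,d_Y\ge3$, and let $[a_*]=1/d_X$, $[b_*]=1/d_Y$. For $f,g\in L^2$,*
$$\int_0^{2\pi}|\langle U(t)f,g\rangle|\,dt\le C\|f\|_{L^{b_*'}_YL^2}\|g\|_{L^{a_*'}_XL^2}.$$

*Proof.* **Step 1: a splitting.** The first two steps apply to subspaces of any dimensions. Set
$$X_0=X\cap Y^\perp,\quad Y_0=Y\cap X^\perp,\quad X_1=X\ominus X_0,\quad Y_1=Y\ominus Y_0.$$
Then $\mathbb R^n=X_0\oplus Y_0\oplus Z$ orthogonally, with $X_1,Y_1\subset Z$. Moreover $Y_1\cap X_1^\perp=X_1\cap Y_1^\perp=\{0\}$. Hence $X_1$ and $Y_1$ have the same dimension $m$, and orthogonal projection maps $Z\ominus X_1$ bijectively onto $Z\ominus Y_1$.

For a function $h$ on $Z$, let $\tilde h$ be its partial Fourier transform in $Z\ominus Y_1$. Then
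$$|\widehat h(\xi)|\le C\int_{Y_1}|\tilde h(y,\pi_{Z\ominus Y_1}\xi)|\,dy.$$
Fix the $X_1$ component of $\xi$ and take the $L^2$ norm in the other component. The bijectivity just noted and Plancherel's theorem give $\|\widehat h\|_{L^\infty_{X_1}L^2}\le C\|h\|_{L^1_{Y_1}L^2}$. Mehler's formula and interpolation with unitarity yield
$$\|U_Z(t)h\|_{L^c_{X_1}L^2}\le C|\sin t|^{-m[c]}\|h\|_{L^{c'}_{Y_1}L^2},\qquad 2\le c\le\infty.\tag{5}$$

**Step 2: assembling the three factors.** For $j\ge0$ let
$$J_j=\{t\in[0,2\pi]:2^{-j-1}<|\sin t|\le2^{-j}\},\qquad I_j(f,g)=\int_{J_j}|\langle U(t)f,g\rangle|\,dt.$$
Let $a,b,c\in[2,\infty)$. Assume that $1/\rho:=\frac12[a]\dim X_0$ and $1/\tilde\rho:=\frac12[b]\dim Y_0$ are at most $\frac12$. We claim
$$I_j(f,g)\le C2^{-j(1-m[c]-1/\rho-1/\tilde\rho)}\|f\|_{L^{b'}_{Y_0}L^{c'}_{Y_1}L^2}\|g\|_{L^{a'}_{X_0}L^{c'}_{X_1}L^2}.\tag{6}$$

Put $f_t=U_{X_0}(t)f$ and $g_t=U_{Y_0}(-t)g$. Since the factors commute, $\langle U(t)f,g\rangle=\langle U_Z(t)f_t,g_t\rangle$. By (5) and Hölder's inequality, its modulus is at most
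$$C|\sin t|^{-m[c]}\,\|f_t\|_{L^{b'}_{Y_0}L^a_{X_0}L^{c'}_{Y_1}L^2}\,\|g_t\|_{L^b_{Y_0}L^{a'}_{X_0}L^{c'}_{X_1}L^2}.$$
Minkowski's inequality and (4) on $X_0$ give
$$\|f_t\|_{L^\rho_tL^{b'}_{Y_0}L^a_{X_0}L^{c'}_{Y_1}L^2}\le\|f_t\|_{L^{b'}_{Y_0}L^{c'}_{Y_1}L^2_{Z\ominus Y_1}L^\rho_tL^a_{X_0}}\le C\|f\|_{L^{b'}_{Y_0}L^{c'}_{Y_1}L^2}.$$
The same argument, with $L^{\tilde\rho}_tL^b_{Y_0}$, applies to $g_t$. Hölder's inequality in $t$ and $|J_j|\le C2^{-j}$ prove (6).

If $m=0$, we can take $(a,b)=(a_*,b_*)$ and integrate over all of $[0,2\pi]$. This proves the proposition in that case. Assume from now on that $m\ge1$.

**Step 3: a neighbourhood of the endpoint.** We claim that, for all $(a,b)$ sufficiently near $(a_*,b_*)$,
$$I_j(f,g)\le C2^{j(\lambda+\mu)}\|f\|_{L^{b'}_YL^2}\|g\|_{L^{a'}_XL^2},\qquad \lambda=\frac{d_X[a]-1}2,\quad\mu=\frac{d_Y[b]-1}2.\tag{7}$$
By symmetry assume $[a]\ge[b]$. Define
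$$\theta=d_X([a]-[b]),\qquad [c]=\frac{[b]}{1-\theta}.$$
Near the endpoint, $\theta$ is near $1-d_X/d_Y$ and $[c]$ is near $1/d_X$. Since $m\ge1$, we therefore have
$$0\le\theta<1,\qquad c<\infty,\qquad (d_X-m)[c]<1,\qquad (d_Y-m)[b]<1.$$

Apply (6) to $(X,Y)$ with exponents $(c,b,c)$. Also apply it to the orthogonal pair $(X,Y_0)$ with exponents $(a_*,b,2)$. We obtain
$$I_j\le C2^{-je_0}\|f\|_{L^{b'}_{Y_0}L^{c'}_{Y_1}L^2}\|g\|_{L^{c'}_XL^2},\qquad I_j\le C2^{-je_1}\|f\|_{L^{b'}_{Y_0}L^2_{Y_1}L^2}\|g\|_{L^{a_*'}_XL^2},$$
where
$$e_0=1-\tfrac12(d_X+m)[c]-\tfrac12(d_Y-m)[b],\qquad e_1=\tfrac12-\tfrac12(d_Y-m)[b].$$
Interpolate the linear operators $\int_{J_j}\phi(t)U(t)\,dt$, for $|\phi|\le1$, with parameter $\theta$. Then take the supremum over $\phi$. This gives (7), because
$$(1-\theta)[c]=[b],\qquad (1-\theta)[c]+\theta[a_*]=[a],\qquad (1-\theta)e_0+\theta e_1=-\lambda-\mu.$$

**Step 4: summation, as in [KeT].** Let $f^*$ be the decreasing rearrangement of $y\mapsto\|f(y,\cdot)\|_2$ on $Y$. Put $t_l=2^{ld_Y/2}$ for $l\in\mathbb Z$. Let $f_l$ be the part of $f$ where
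$$f^*(t_{l+1})<\|f(y,\cdot)\|_2\le f^*(t_l),$$
and let $c_l=t_l^{1/b_*'}f^*(t_l)$. Then $f=\sum f_l$ and
$$\|f_l\|_{L^{b'}_YL^2}\le Cc_l2^{l\mu},\qquad \|(c_l)\|_{\ell^2}\le\|(c_l)\|_{\ell^{b_*'}}\le C\|f\|_{L^{b_*'}_YL^2}.$$
Decompose $g=\sum g_i$ in the same way, with coefficients $\tilde c_i$. In (7) we may choose $\lambda,\mu\in\{\pm\epsilon\}$ independently, for a fixed small $\epsilon>0$. Hence
$$I_j(f_l,g_i)\le Cc_l\tilde c_i\,2^{-\epsilon|j+l|-\epsilon|j+i|}.$$
By the Cauchy–Schwarz and Young inequalities, the sum over $i,j,l$ is at most $C\|(c_l)\|_{\ell^2}\|(\tilde c_i)\|_{\ell^2}$. $\square$

For $\tau\in\mathbb Z+\frac12$ let $T_\tau=(\mathcal N-\tau-\partial_s)^{-1}$. This is the bounded operator on $L^2(\mathbb R_s\times\mathbb R^n)$ with Fourier multiplier $R(\sigma)=(\mathcal N-\tau-i\sigma)^{-1}$.

**Proposition 6.** *Uniformly in $\tau\in\mathbb Z+\frac12$, for all $\alpha,\beta$ and $F\in C_c^\infty(\mathbb R\times\mathbb R^n)$,*
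$$\|T_\tau F\|_{L^2(\mathbb R;E_\alpha)}\le C\|F\|_{L^2(\mathbb R;E'_\beta)}.$$

*Proof.* Lemma 4 and its dual show that, for a bounded function $h$,
$$\|h(\mathcal N)\|_{E'_\beta\to E_\alpha}\le C\sum_{j\ge0}2^{j(\gamma_\alpha+\gamma_\beta)}\sup_{2^{j-1}\le|\ell-\tau|<2^j}|h(\ell)|.\tag{8}$$

Suppose first that $\gamma_\alpha+\gamma_\beta<1$. The operator $T_\tau$ is convolution in $s$ with a kernel $h_s(\mathcal N)$, where $|h_s(\ell)|\le e^{-|s||\ell-\tau|}$. By (8),
$$\int\|h_s(\mathcal N)\|_{E'_\beta\to E_\alpha}\,ds\le C\sum_{j\ge0}2^{j(\gamma_\alpha+\gamma_\beta-1)}\le C.$$
Young's inequality finishes this case.

Otherwise $d_\alpha,d_\beta\ge3$. Checking on each eigenspace gives
$$R(\sigma)=\frac{i}{1+e^{-2\pi\sigma}}\int_0^{2\pi}e^{it\tau-t\sigma}U(t)\,dt.$$
Since $e^{-t\sigma}\le1+e^{-2\pi\sigma}$, Proposition 5 gives $\|R(\sigma)\|_{E'_\beta\to E_\alpha}\le C$.

By (8), the dyadic series for $R(\sigma)-R(0)$ and for its derivative converge locally uniformly in operator norm. So $R$ is $C^1$, and
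$$\|R'(\sigma)\|_{E'_\beta\to E_\alpha}\le C\sum_{j\ge0}\frac{2^j}{4^j+\sigma^2}\le\frac C{1+|\sigma|}.$$
The multiplier theorem applies. $\square$

## 4. Carleman estimates

Throughout this section $f\in H^1(\mathbb R^n;\mathbb C^L)$, $\Delta f\in L^1$, and
$$|\Delta f|\le\sum_\beta F_\beta,\qquad 0\le F_\beta\in E'_\beta.$$
All these functions are supported in a compact set $K$.

Let $\tau\in\mathbb Z+\frac12$, $\nu=\tau+n/2$, $k\in\mathbb R^n$ and $\kappa\ge|k|$. Define
$$\omega(r,x)=r^{-\nu}\exp\Big(-\frac{|x|^2}{2r^2}+k\cdot x+\frac{\kappa^2r^2}2\Big),\qquad P[h](x)=\Big(\int_0^\infty|h(r)|^2\omega(r,x)^2\frac{dr}r\Big)^{1/2}.$$

**Lemma 7.** *For $\chi\in C_c^\infty(0,\infty)$, with $C$ independent of $\tau,k,\kappa,\chi,K$,*
$$\sum_\alpha\|P[r^{2\gamma_\alpha}\chi]f\|_{E_\alpha}\le C\sum_\beta\|P[r^{2-2\gamma_\beta}\chi]F_\beta\|_{E'_\beta}+C\|P[r\chi']f\|_2.$$

*Proof.* Work componentwise. Splitting $\Delta f$ in proportion to the majorants, we may replace the hypothesis by $\Delta f=\sum F_\beta$, with complex $F_\beta$. By mollification and (3), we may take all functions smooth.

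First let $\kappa=|k|$. Set $\phi=\log(r^{n/2}\omega)$ and change variables by
$$r=e^s,\qquad y=x/r+rk.$$
Then $\nabla_y=r\nabla_x$ and $\partial_s=r\partial_r-r^2\nabla_x\phi\cdot\nabla_x$. For any smooth $\Phi(r,x)$,
$$(\mathcal N-\tau-\partial_s)(e^\phi\Phi)=-e^\phi\Big(\frac{r^2}2\Delta_x\Phi+r\partial_r\Phi\Big).\tag{9}$$
Indeed, the terms containing $\nabla_x\Phi$ cancel, and the coefficient of $e^\phi\Phi$ is
$$\tfrac12|x/r-rk|^2+\tfrac12|x/r+rk|^2-|x|^2/r^2-r^2|k|^2=0.$$

Passing from $x$ to $y$ multiplies the $E_\alpha$ norm by $r^{-n/2+2\gamma_\alpha}$ and the $E'_\beta$ norm by $r^{-n/2-2\gamma_\beta}$. Apply (9) to $\Phi=\chi(r)f(x)$ and use Proposition 6:
$$\sum_\alpha\int\|r^{2\gamma_\alpha}\chi\omega f\|_{E_\alpha}^2\frac{dr}r\le C\sum_\beta\int\|r^{2-2\gamma_\beta}\chi\omega F_\beta\|_{E'_\beta}^2\frac{dr}r+C\int\|r\chi'\omega f\|_2^2\frac{dr}r.\tag{10}$$

Now let $\kappa>|k|$. Take the inequality just proved with $\tau-j$ in place of $\tau$. Multiply it by $(\kappa^2-|k|^2)^j/j!$ and sum over $j\ge0$. This inserts the factor $e^{(\kappa^2-|k|^2)r^2}$ in every integral, and so proves (10) for $\kappa$.

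Finally, $a'_\beta\le2\le a_\alpha$. Minkowski's inequality therefore moves the $r$-integration innermost on both sides. $\square$

Fix a smooth $0\le\chi_0\le1$, supported in $[10^{-3},10^3]$ and equal to $1$ on $[10^{-2},10^2]$. For $0<\eta\le10^{-3}$ and $\tau\ge1$ put
$$\psi(t,x)=1-\log t-\frac{|x|^2}t+\eta^2t,\qquad \Omega(x)^2=\int\chi_0(t)^2e^{\tau\psi(t,x)}\frac{dt}t,\qquad \Omega_k=e^{k\cdot x}\Omega.$$
With $z=|x|^2/t$ we have
$$\psi=-2\log|x|+(1+\log z-z)+\eta^2t.\tag{11}$$
The bracket is nonpositive and vanishes at $z=1$. Also $\eta^2t\le\eta$ on the support of $\chi_0$. Consequently,
$$c\tau^{-1/2}|x|^{-\tau}\le\Omega(x)\le Ce^{\eta\tau}|x|^{-\tau}\quad(\tfrac14\le|x|\le2),\qquad |\nabla\log\Omega|\le C\tau\quad(|x|\le3).\tag{12}$$
For the lower bound, integrate over $|x|^2\le t\le|x|^2+1/\tau$.

**Proposition 8.** *There is $\tau_0$ such that the following hold for all $\tau\in\mathbb Z+\frac12$ with $\tau\ge\tau_0$.*

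*(i) If $0\notin K$, then*
$$\sum_\alpha\tau^{-\gamma_\alpha}\big\||x|^{2\gamma_\alpha-\nu}f\big\|_{E_\alpha}\le C\sum_\beta\tau^{\gamma_\beta-1}\big\||x|^{2-2\gamma_\beta-\nu}F_\beta\big\|_{E'_\beta}.\tag{13}$$

*(ii) If $K\subset\{\frac14\le|x|\le2\}$ and $|k|\le\eta\tau$, then*
$$\sum_\alpha\tau^{-\gamma_\alpha}\|\Omega_kf\|_{E_\alpha}\le C\sum_\beta\tau^{\gamma_\beta-1}\|\Omega_kF_\beta\|_{E'_\beta}.\tag{14}$$

*The constants are independent of $\tau,k,\eta,K$.*

*Proof.* (i) Take $k=0$, $\kappa=0$ and $\chi(r)=\chi_0(r^\epsilon)$ in Lemma 7, and let $\epsilon\to0$. The last term disappears, since $|r\chi'|\le C\epsilon$. For $0\le\ell\le2$,
$$P[r^\ell]^2=\tfrac12\Gamma(\nu-\ell)|x|^{2\ell-2\nu},\qquad \Gamma(\nu-\ell)\asymp\Gamma(\nu)\tau^{-\ell}.$$
This gives (13).

(ii) Take $\kappa=\eta\tau$ and $\chi(r)=\chi_0(\tau r^2)$. The substitution $t=\tau r^2$ gives
$$P[r^\ell\chi]\asymp c_\tau\tau^{-\ell/2}\Omega_k,\qquad 0\le\ell\le2,\qquad c_\tau=\tau^{\nu/2}e^{-\tau/2}.$$
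If $x\in K$ and $\chi_0'(t)\ne0$, then $z\ge6.25$ or $z\le0.04$. The bracket in (11) is then less than $-2$. By (12),
$$P[r\chi']\le Cc_\tau\tau^{1/2}e^{-\tau/2}\Omega_k\quad\text{on }K.$$
For large $\tau$, the last term of Lemma 7 is absorbed by the term $\alpha=0$. $\square$

## 5. An averaged form of Wolff's lemma

**Lemma 9.** *Let $2<a\le\infty$ and $1/q=[a]$. Let $h\ge0$ be bounded, compactly supported and nonzero in $L^1(\mathbb R^d)$. Then, for every $W\ge0$,*
$$\left\|\frac{\|We^{k\cdot x}h\|_{L^{a'}_x}}{\|e^{k\cdot x}h\|_{L^a_x}}\right\|_{L^q(\mathbb R^d,dk)}\le C_d\|W\|_{L^q(\mathbb R^d)}.$$

*Proof.* Put $\phi_k(x)=e^{k\cdot x}h(x)/\|e^{k\cdot x}h\|_a$. For $\operatorname{Re}z\ge0$ define
$$S_zG(k)=\Big(\frac z{1+z}\Big)^{d/2}\int_{\{h>0\}}G(x)\phi_k(x)^z\,dx.$$
The prefactor has modulus at most $\min(1,|z|^{d/2})$. Tested on simple functions of bounded support, this family is holomorphic for $\operatorname{Re}z>0$. It is continuous and bounded on each strip $0\le\operatorname{Re}z\le b$.

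For $z=it$, the normalizing denominator in $\phi_k$ contributes only a unimodular function of $k$. What remains is the Fourier transform of $Gh^{it}1_{\{h>0\}}$ at $-tk$. Plancherel's theorem gives
$$\|S_{it}\|_{L^2\to L^2}\le(2\pi)^{d/2}.$$

Suppose $a<\infty$. Since $\int\phi_k^a=1$, we have $\|S_{a+it}\|_{L^\infty\to L^\infty}\le1$. By Stein's theorem, $S_{a'}$ is bounded on $L^s$ with norm at most $(2\pi)^{d/2}$, where
$$\frac1s=\frac12\Big(1-\frac{a'}a\Big)=\frac{a'}q.$$
Take $G=W^{a'}$. The prefactor at $z=a'$ is at least $2^{-d/2}$, so the claim follows.

If $a=\infty$, then $\phi_k\le1$, and the tested family is bounded in the whole half-plane. The maximum principle gives $\|S_1\|_{L^2\to L^2}\le(2\pi)^{d/2}$. This is the claim, since $a'=1$ and $q=2$. $\square$

## 6. Proof of Theorem 1

For a ball $B_R=B_R(x_0)\Subset D$, write $M(R)=\|u\|_{L^2(B_R)}$ and
$$\mathsf v(R)=\sum_{\alpha\ge1}R^{2-4\gamma_\alpha}\|V_\alpha\|_{L^{p_\alpha}(\pi_\alpha B_R)},\qquad \mathsf w(R)=\sum_{\alpha\ge1}R^{1-2\gamma_\alpha}\|W_\alpha\|_{L^{2p_\alpha}(\pi_\alpha B_R)}.$$
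The quantities $\mathsf v$ and $\mathsf w$ are invariant under translating and rescaling (1). They tend to zero with $R$, locally uniformly in $x_0$. When working in $B_R$, we set the potentials equal to zero outside $\pi_\alpha B_R$.

If $\mathsf v(R)+\mathsf w(R)$ is small, we have the Caccioppoli inequality
$$\|\varphi\nabla u\|_2\le C\|u\nabla\varphi\|_2,\qquad\varphi\in C_c^\infty(B_R;\mathbb R).\tag{15}$$
To see this, rescale to $R=1$ and pair $\Delta u$ with $\varphi^2\bar u$, as (2) and (3) permit. Those inequalities and Poincaré's inequality give
$$\|\varphi\nabla u\|_2^2\le2\|\varphi\nabla u\|_2\|u\nabla\varphi\|_2+C(\mathsf v+\mathsf w)\big(\|\varphi\nabla u\|_2^2+\|u\nabla\varphi\|_2^2\big),$$
and (15) follows.

### 6.1. A three-ball inequality with almost optimal exponent

**Proposition 10.** *For each $0<\sigma<\frac12$ there are $\epsilon_\sigma,C_\sigma>0$ such that $\mathsf v(2R)+\mathsf w(2R)\le\epsilon_\sigma$ implies*
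$$M(R)\le C_\sigma M(R/2)^{\frac12-\sigma}M(2R)^{\frac12+\sigma}.$$

*Proof.* Normalize to $x_0=0$ and $R=1$. Fix $\eta\le10^{-3}$ with $e^{6\eta}\le4^\sigma$, and write $\epsilon=\mathsf v(2)+\mathsf w(2)$. Consider the shells
$$S_-=\{\tfrac12e^{-2\eta}\le|x|\le\tfrac12e^{-\eta}\},\qquad S_+=\{2e^{-2\eta}\le|x|\le2e^{-\eta}\}.$$
Let $0\le\zeta\le1$ be smooth, equal to $1$ between the shells, and zero for $|x|\le\frac12e^{-2\eta}$ and for $|x|\ge2e^{-\eta}$. Put $f=\zeta u$. We may assume $f\not\equiv0$, since otherwise $M(1)=M(1/2)$.

We have $|\Delta f|\le\sum F_\beta$, where
$$F_\beta=V_\beta|f|+W_\beta|\nabla f|\quad(\beta\ge1),\qquad F_0=2|\nabla\zeta||\nabla u|+|\Delta\zeta||u|+\sum_{\beta\ge1}W_\beta|\nabla\zeta||u|.$$
The function $F_0$ is supported in the shells. By (2), (3) and (15),
$$\|F_0\|_{L^2(S_-)}\le C_\eta M(1/2),\qquad\|F_0\|_{L^2(S_+)}\le C_\eta M(2).\tag{16}$$

Fix a half-integer $\tau\ge\tau_0$. For $|k|\le\eta\tau$, let $\mathcal L_k$ and $\mathcal R_k$ be the sums on the left and right of (14). They are finite, and $\mathcal L_k\le C\mathcal R_k$. We estimate the terms of $\mathcal R_k$ with $\beta\ge1$.

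**The potentials $V_\beta$.** Since $\gamma_\beta-1\le-\gamma_\beta$, (2) bounds their contribution by $\epsilon\mathcal L_k$.

**Splitting the gradient.** Multiplying the fundamental solution of $\Delta$ by a cutoff gives a kernel $\Gamma_0$, supported in $B_1$, with
$$\Delta\Gamma_0=\delta_0-\varphi_0,\qquad \varphi_0\in C_c^\infty(B_1),\qquad |\nabla\Gamma_0|\le C|x|^{1-n}.$$
Rescale the identity $f=\varphi_0*f+\Gamma_0*\Delta f$ to length $1/\tau$ and differentiate. This gives
$$|\nabla f|\le C\tau g+CK_\tau*|\Delta f|,\tag{17}$$
where
$$g(x)=\tau^n\int_{B_{1/\tau}(x)}|f|,\qquad K_\tau(x)=|x|^{1-n}1_{\{|x|\le1/\tau\}}.$$
Note that $g$ does not depend on $k$. By (12), $\Omega_k$ changes by a bounded factor over distances $1/\tau$ in $B_3$. It can therefore be moved inside both convolutions, at the cost of a constant.

**The second term of (17).** The kernel $K_\tau$ is bounded by a constant times the positive Bessel kernel of $(\tau^2-\Delta)^{-1/2}$. By (3),
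$$\|\Omega_k(K_\tau*|\Delta f|)\|_2\le C\sum_\beta\tau^{2\gamma_\beta-1}\|\Omega_kF_\beta\|_{E'_\beta}\le C\tau^{1/2}\mathcal R_k.$$
By (2) and $\tau^{\gamma_\beta-1}\le\tau^{-1/2}$, this term contributes at most $C\epsilon\mathcal R_k$.

**The first term of (17).** Here we choose $k$. Define
$$\varrho_\beta(k)=\frac{\|W_\beta\Omega_kg\|_{E'_\beta}}{\|\Omega_kg\|_{E_\beta}}.$$
Write $k=(k',k'')$ and $x=(x',x'')$ in $X_\beta\oplus X_\beta^\perp$. For fixed $k''$, apply Lemma 9 to
$$h(x')=\|e^{k''\cdot x''}\Omega g\|_{L^2(dx'')}.$$
It gives $\|\varrho_\beta(\cdot,k'')\|_{L^{2p_\beta}(X_\beta)}\le C\epsilon$, uniformly in $k''$.

By Fubini's theorem and Hölder's inequality, the mean of $\varrho_\beta$ over $\{|k|\le\eta\tau\}$ is at most $C\epsilon(\eta\tau)^{-2\gamma_\beta}$. Hence this ball contains a single $k$ with
$$\sum_{\beta\ge1}\tau^{2\gamma_\beta}\varrho_\beta(k)\le C\epsilon/\eta.$$
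For this $k$, the first term of (17) contributes at most
$$C\sum_{\beta\ge1}\tau^{\gamma_\beta}\varrho_\beta(k)\|\Omega_kg\|_{E_\beta}\le C\sum_{\beta\ge1}\tau^{2\gamma_\beta}\varrho_\beta(k)\,\tau^{-\gamma_\beta}\|\Omega_kf\|_{E_\beta}\le C\epsilon\eta^{-1}\mathcal L_k.$$

**Conclusion.** Altogether,
$$\mathcal R_k\le\tau^{-1}\|\Omega_kF_0\|_2+C\epsilon\eta^{-1}\mathcal R_k.$$
Choose $\epsilon_\sigma$ so that the last term can be absorbed. Then $\|\Omega_kf\|_2\le C\tau^{-1}\|\Omega_kF_0\|_2$.

By (12), $\Omega_k\ge c\tau^{-1/2}e^{-\eta\tau}$ on $\{\frac12\le|x|\le1\}$, and $\Omega_k\le Ce^{5\eta\tau}2^{\mp\tau}$ on $S_\pm$. Together with (16), this gives
$$M(1)\le C_\eta4^{\sigma\tau}\big(2^\tau M(1/2)+2^{-\tau}M(2)\big)$$
for every half-integer $\tau\ge\tau_0$.

If $M(1/2)=0$, let $\tau\to\infty$. Otherwise take the least such $\tau$ with $4^\tau\ge M(2)/M(1/2)$. Then $4^\tau\le CM(2)/M(1/2)$, and the proposition follows. $\square$

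### 6.2. Proof of (c)

By Proposition 10, vanishing on $B_{R/2}(x)$ implies vanishing on $B_R(x)$ for all small $R$, locally uniformly in $x$. Since $D$ is connected and $u\not\equiv0$, a chain of balls shows that $u$ vanishes on no ball.

Fix $x_0$ and put $\mathcal D(R)=\log(M(2R)/M(R))$. For $R\le R_0$, where $R_0$ depends on $\sigma$, Proposition 10 gives
$$\mathcal D(R/2)\le\Lambda\mathcal D(R)+C_\sigma',\qquad\Lambda=\frac{1+2\sigma}{1-2\sigma}.$$
Thus $\mathcal D(2^{-j}R_0)=O(\Lambda^j)$. Summing, $-\log M(2^{-j}R_0)=O(\Lambda^j)$. Choose $\sigma$ with $\Lambda<2^\delta$. Since $M$ is monotone, (c) follows. $\square$

### 6.3. Proof of (b)

Suppose $u$ vanishes to infinite order at $x_0$. We claim that there is $\epsilon_1>0$ such that, for half-integers $\tau\ge\tau_0$,
$$\mathsf v(R)+\tau\mathsf w(R)\le\epsilon_1\quad\Longrightarrow\quad M(R/4)\le C2^{-\tau}M(R).\tag{18}$$

Normalize to $x_0=0$ and $R=1$. For small $\rho>0$, take a standard cutoff $\zeta$, supported in $B_{3/4}\setminus B_\rho$ and equal to $1$ on $B_{1/2}\setminus B_{2\rho}$. Apply (13) to $f=\zeta u$, with
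$$F_0=2|\nabla\zeta||\nabla u|+|\Delta\zeta||u|,\qquad F_\beta=V_\beta|f|+W_\beta\zeta|\nabla u|\quad(\beta\ge1).$$
Let $\mathcal L<\infty$ be the left side of (13). Since $|x|\le1$ and $\gamma_\beta\le\frac12$, (2) gives
$$\mathcal L\le C\big\||x|^{2-\nu}F_0\big\|_2+C\mathsf v\,\mathcal L+C\mathsf w\,\big\||x|^{1-\nu}\zeta\nabla u\big\|_2.$$
By (15) with $\varphi=|x|^{1-\nu}\zeta$,
$$\big\||x|^{1-\nu}\zeta\nabla u\big\|_2\le C\tau\mathcal L+C\big\||x|^{1-\nu}u\nabla\zeta\big\|_2.$$
For small $\epsilon_1$, the terms containing $\mathcal L$ can be absorbed. Estimating the remaining terms by (15), we get
$$4^\nu\|u\|_{L^2(B_{1/4}\setminus B_{2\rho})}\le\mathcal L\le C2^\nu M(1)+C\rho^{-\nu}M(4\rho).$$
Letting $\rho\to0$ proves (18).

Under the hypothesis of (b), $\mathsf w(R)=O(R^{\varepsilon'})$ for some $\varepsilon'>0$. Subspaces with $d_\alpha\le2$ need no hypothesis here, because $1-2\gamma_\alpha>0$. For small $R$ we may therefore use (18) with $\tau=R^{-\varepsilon'/2}+O(1)$. This gives
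$$M(R/4)\le C\,2^{-R^{-\varepsilon'/2}},$$
which contradicts (c) for $\delta<\varepsilon'/2$. $\square$

### 6.4. Proof of (a)

Suppose $Z=\{u=0\}$ has positive measure. Choose a density point $x_0$ of $Z$ such that each $\pi_\alpha x_0$ is a Lebesgue point of $W_\alpha^{2p_\alpha}$. Almost every point of $Z$ qualifies. The hypothesis of (b) then holds at $x_0$ with $\varepsilon=1$.

Fix $b>2$ with $H^1(B_1)\subset L^b(B_1)$. Hölder's inequality, the rescaled Sobolev inequality and (15) give
$$M(r)\le C\Big(\frac{|B_r\setminus Z|}{|B_r|}\Big)^{[b]}\big(M(r)+r\|\nabla u\|_{L^2(B_r)}\big)\le o(1)\,M(2r)\qquad(r\to0).$$
By iteration, $u$ vanishes to infinite order at $x_0$. This contradicts (b). $\square$

## 7. Proofs of the corollaries

**Proof of Corollary 2.** Fix a ball $Q\subset\mathbb R^d$ so large that $\Psi\not\equiv0$ on $Q^N$. The Helmholtz decomposition in $L^{2p}(\mathbb R^d)$ gives
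$$1_QA=\tilde A+\nabla\vartheta,\qquad \operatorname{div}\tilde A=0,\qquad \tilde A,\nabla\vartheta\in L^{2p}.$$
If $A\in L^q_{\rm loc}$ with $d<q<\infty$, then also $\tilde A\in L^q$.

By (2) and (3), multiplication by $\exp(\pm i\sum_j\vartheta(x_j))$ preserves $H^1_{\rm loc}$, and the weak equation extends to compactly supported $H^1$ test functions. Therefore
$$u=\exp\Big(i\sum_j\vartheta(x_j)\Big)\Psi$$
solves the equation on $Q^N$ with $\tilde A$ in place of $A$. Since $\operatorname{div}\tilde A=0$,
$$|\Delta u|\le\sum_j2|\tilde A(x_j)||\nabla u|+\sum_j\big(|\tilde A|^2+C|B|+|v|+|E|\big)(x_j)|u|+\sum_{i<j}|w(x_i-x_j)||u|.$$

Each of the maps $x\mapsto x_j$ and $x\mapsto x_i-x_j$ is an orthogonal projection onto a $d$-dimensional subspace followed by a linear isomorphism. So this inequality has the form (1), and Theorem 1 applies on $Q^N$. Finally, $|u|=|\Psi|$ and $Q$ can be arbitrarily large. $\square$

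**Proof of Corollary 3.** We follow the classical argument [HK, L]. Both Hamiltonians have as form domain the subspace of $H^1$ with the prescribed symmetry. Let $\Psi_1,\Psi_2$ be the ground states, $\lambda_1,\lambda_2$ their energies, and $\rho$ their common density. The variational principle gives
$$\lambda_1\le\langle\Psi_2,H(v_1)\Psi_2\rangle=\lambda_2+\int(v_1-v_2)\rho,$$
and the same inequality with the indices exchanged. Adding the two shows that both are equalities. Hence $\Psi_2$ is also a ground state of $H(v_1)$.

By permutation symmetry, both eigenvalue equations for $\Psi_2$ hold against all test functions. Subtracting them gives
$$\Big(\sum_j(v_1-v_2)(x_j)-(\lambda_1-\lambda_2)\Big)\Psi_2=0\quad\text{a.e.}$$
By Corollary 2, $\Psi_2\ne0$ almost everywhere, so the bracket vanishes almost everywhere. By Fubini's theorem, $v_1-v_2$ is the constant $(\lambda_1-\lambda_2)/N$. $\square$
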